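\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\epsilon}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caF}{\mathcal F}
\newcommand{\caH}{\mathcal H}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}

\title{Invariance principle for tagged particles\\ in asymmetric exclusion out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
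Central limit theorems for a tagged particle in a driven lattice gas have required a stationary initial state, or a dynamics in which particles keep their order. We prove one that requires neither. For asymmetric exclusion on $\Z$ with overtaking, started from any density profile bounded away from $0$ and $1$, we find the limiting fluctuations of a tagged particle at all times on the Euler scale, before and after shocks form. They are Gaussian, except when the particle is in a shock, where they are a minimum of Gaussians. The proof shows that the rank of the particle homogenizes to a Brownian motion, while the unlabeled system follows the Hopf--Lax formula up to an error $n^{4/9+\eps}$.
\end{abstract}

\section{Introduction}

The asymmetric exclusion process is a Markov process $\eta_t\in\{0,1\}^\Z$ in which a particle at $x$ jumps to $x+z$ at rate $p(z)$, provided that this site is empty. We assume throughout that, for some $r\ge2$,
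\begin{equation}\label{E:p}
p(1),\dots,p(r)>0,\qquad p(z)=0\ \text{ for $z=0$ and $|z|>r$},\qquad m:=\sum_z z\,p(z)>0 .
\end{equation}
The rates of jumps to the left are otherwise arbitrary and may vanish. The process is not reversible, particles overtake each other, and no exact solution is known. The Bernoulli measures $\nu_\rho$ are invariant and carry the current $j(\rho)=m\rho(1-\rho)$.

There are two ways to follow a particle. One may number the particles from left to right and follow a fixed number. This gives the analogue of the push-tagged particle, for which Crawford and De Roeck \cite{CD} proved an invariance principle in the stationary Toom model. Or one may follow a physical particle through its jumps. This is the ordinary tagged particle $X_t$, and we study it away from stationarity.

Fix $0<\rho_-\le\rho_+<1$ and a measurable profile $\rho_0:\R\to[\rho_-,\rho_+]$, and let $u_0(y)=\int_0^y\rho_0$. For each $n$, start from independent occupation variables with $\prob(\eta_0(x)=1)=n[u_0(\frac xn)-u_0(\frac{x-1}n)]$, and tag the last particle in $(-\infty,0]$. Its macroscopic trajectory is
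\begin{equation}\label{E:gamma}
\gamma(t)=mt+\min_{y\ge0}\Big\{y-2\sqrt{mt\,u_0(y)}\Big\}.
\end{equation}
Let $\caM(t)$ be the set of minimizers. These are the starting points of the characteristics that reach the particle at time $t$, and the one from $y$ carries the density $\rho(t,y)=\sqrt{u_0(y)/(mt)}$. We call $t>0$ \emph{regular} if $\caM(t)$ is a single point $y$, and then write $\rho(t)=\rho(t,y)$. Otherwise $t$ is a \emph{shock time}. The minimum in \eqref{E:gamma} is concave in $\sqrt t$ and has a corner at each shock time, so there are at most countably many of those. Our main result is the following.

\begin{theorem}[Functional CLT out of equilibrium]\label{T:main}
There is a bounded measurable function $\sigma^2:(0,1)\to(0,\infty)$, depending only on $p$, with the following property. Let $B$ be a standard Brownian motion. Let $W$ be an independent centered Gaussian process on $\R$ with independent increments and $\E W(y)^2=|\int_0^y\rho_0(1-\rho_0)|$. Put $A(t)=\int_0^t\sigma^2(\rho(s))\,\dd s$. Then
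\begin{equation}\label{E:main}
\frac{X_{nt}-n\gamma(t)}{\sqrt n}\quad\Rightarrow\quad Z(t):=\min_{y\in\caM(t)}\frac{B(A(t))-W(y)}{\rho(t,y)},\qquad Z(0):=0 .
\end{equation}
The convergence holds for finite dimensional distributions on $[0,\infty)$, and in Skorohod space on every compact interval that contains no shock time.
\end{theorem}

No smoothness of the profile is assumed, so shocks and rarefaction fans are both covered. Since $\rho(t,y)$ is evaluated at the final time, a shock from density $\lambda$ up to $\lambda'$ multiplies the fluctuation accumulated before it by $\lambda/\lambda'$. For a constant profile $\rho$, the limit is a Brownian motion with diffusion constant $m(1-\rho)+\sigma^2(\rho)/\rho^2$. On the way we prove a hydrodynamic limit with an error below the central limit scale, Theorem~\ref{T:height}. We do not treat kernels that violate \eqref{E:p}, profiles that reach $0$ or $1$, or the Toom model, whose range is infinite.

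We end with a review of earlier work. In equilibrium, the invariance principle for a tagged particle in an exclusion process is due to Kipnis and Varadhan \cite{KV} for symmetric rates, to Varadhan \cite{V} for zero drift, and to Sethuraman, Varadhan and Yau \cite{SVY} for $d\ge3$. With a drift in $d=1$, Kipnis \cite{K} treated nearest neighbor jumps. For longer jumps Sethuraman \cite{Se} obtained diffusive bounds on the variance and left the limit theorem open. Out of equilibrium there are central limit theorems for one-dimensional systems without drift \cite{JL,JLS}. For driven systems, Rezakhanlou proved the hydrodynamic limit \cite{R91} and a law of large numbers for tagged particles \cite{R94}. The closest results to ours are those of Sepp\"al\"ainen \cite{Sep} on Hammersley's process and of Rezakhanlou \cite{R02} on totally asymmetric nearest neighbor exclusion; see also \cite{FF} for a single shock. In these models particles keep their order, so the term $B$ is absent. Moreover \cite{Sep,R02} rely on an exact microscopic Hopf--Lax formula, which we do not have. Near a constant density, the height function of finite range exclusion is studied on the KPZ scale in \cite{QS}. Ideas taken from other works are credited where they are used.

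\subsection{Preliminaries: Heights and Ranks on $\Z$}

We attach a Poisson clock of rate $p(y-x)$ to each ordered pair $(x,y)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. The initial data and the clocks generate the filtration $(\caF_t)$. Processes that use the same clocks are called coupled. Coupling preserves the coordinatewise order.

The \emph{height function} is defined by $h_0(0)=0$, by $h_t(x)-h_t(x-1)=\eta_t(x)$, and by the rule that $h_t(x)$ decreases (increases) by one when a particle leaves (enters) $(-\infty,x]$. We interpolate it linearly in $x$. A particle at $x$ has \emph{rank} $h_t(x)$. Let $Y^k_t$ be the position of rank $k$, and let $\xi^k_t=\eta_t(Y_t^k+\cdot)$ be the configuration seen from there. We write $\theta$ for the shift to the next particle, so that $\xi_t^{k+1}=\theta\xi_t^k$. It preserves $\nu^0_\rho:=\nu_\rho(\,\cdot\mid\eta(0)=1)$ and is ergodic, since the gaps are i.i.d. The rank of the tagged particle is $N_t=h_t(X_t)$, with $N_0=0$.

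Each of $X$, $N$, $Y^k$ and $h(x)$ changes at a bounded rate, by at most $r$ at a time. So its variation during a time $t$ is dominated by $r$ times a Poisson variable of mean $Ct$. We call this the \emph{Poisson bound}.

A jump over other particles permutes finitely many ranks cyclically. Let $\pi_{s,t}k$ be the rank at time $t$ of the particle that had rank $k$ at time $s$. For such a permutation $\pi$, put
\begin{equation}\label{E:Hpi}
H_\pi(k)=\sum_{i\le k}(\pi i-k-\tfrac12)^++\sum_{i>k}(k+\tfrac12-\pi i)^+ .
\end{equation}
Equally many ranks cross $k+\frac12$ in each direction. Hence $H_\pi(k)=\sum_i(\one_{i\le k}-\one_{\pi i\le k})\,\pi i$, and
\begin{equation}\label{E:div}
\pi k-k=H_\pi(k)-H_\pi(k-1).
\end{equation}
Thus the displacement of ranks is a gradient, whatever the state of the system.

An event holds \emph{with overwhelming probability} (w.o.p.) in $n$ if it fails with probability at most $C\e^{-n^c}$. Constants may depend on $p$ and on the bounds imposed on the densities. We use four standard facts.
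\begin{itemize}
\item[(F1)] Every translation invariant stationary measure is a mixture of the $\nu_\rho$ \cite[Theorem VIII.3.9]{L}.
\item[(F2)] Under $\nu_\rho$, the time reversal of $\eta_t$ is the exclusion process with rates $p(-\cdot)$. Under $\nu_\rho^0$, the environment $\zeta_t:=\xi_t^{N_t}$ seen from the tagged particle is stationary and ergodic, and its time reversal is the environment process for $p(-\cdot)$. See \cite{Sa} and \cite[Chapter 6]{KLO}.
\item[(F3)] Let $Q$ be a quadratic form with matrix $\mathsf A$ in independent centered variables bounded by one. Then $\|Q-\E Q\|_q\le C(\sqrt q\,\|\mathsf A\|_{\rm HS}+q\|\mathsf A\|_{\rm op})$ for $q\ge1$ (Hanson--Wright \cite{RV}).
\item[(F4)] If a martingale $M$ starts at $0$ and has jumps at most $a$, then for all $q,V>0$ we have $\prob(|M_t|\ge C(\sqrt{qV}+qa),\ \langle M\rangle_t\le V)\le2\e^{-q}$ (the Bernstein--Freedman inequality).
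\end{itemize}

\section{Statement of Results and the Key Lemma}

Independence of the initial occupation variables plays no role. We need only the following two properties of the initial laws. The product measures of Theorem~\ref{T:main} have both, the second by Donsker's theorem.

\begin{assumption}[Comparison with equilibrium]\label{A:sand}
For every $n$, the law of $\eta_0$ lies between $\nu_{\rho_-}$ and $\nu_{\rho_+}$ in the stochastic order.
\end{assumption}

\begin{assumption}[Initial fluctuations]\label{A:W}
There is a function $u_0$ with $u_0(0)=0$ and slopes in $[\rho_-,\rho_+]$ such that $W_n(y):=n^{-1/2}(h_0(ny)-nu_0(y))$ converges in law, locally uniformly, to a continuous process $W$.
\end{assumption}

\begin{theorem}\label{T:rank}
Under Assumptions \ref{A:sand} and \ref{A:W}, let $B_n(t)=N_{nt}/\sqrt n$. Then $(W_n,B_n)\Rightarrow(W,B\circ A)$, where $B$ is a standard Brownian motion independent of $W$. Moreover \eqref{E:main} holds in the sense of Theorem~\ref{T:main}.
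\end{theorem}

Ranks are converted into positions by the next result. The Hopf--Lax semigroup of the equation $\partial_tu+j(\partial_xu)=0$ is
\[
\caH_tu(x)=\max_{y\in\R}\Big\{u(y)-\frac{(y-x+mt)^2}{4mt}\Big\}.
\]
If $u$ has slopes in $[0,1]$, then all maximizers satisfy $|y-x|\le mt$.

\begin{theorem}[Hopf--Lax formula below the central limit scale]\label{T:height}
Fix $\eps>0$ and $I=[a_-,a_+]\subset(0,1)$. Let $h_0$ be deterministic, with
\begin{equation}\label{E:reg}
a_-(x'-x)-n^{1/3}\le h_0(x')-h_0(x)\le a_+(x'-x)+n^{1/3}\qquad(-n^3\le x\le x'\le n^3).
\end{equation}
Then w.o.p.\ in $n$, uniformly in $h_0$,
\[
\sup_{0<t\le n,\ |x|\le n}|h_t(x)-\caH_th_0(x)|\le n^{4/9+\eps}.
\]
\end{theorem}

We take $a_-=\rho_-/2$ and $a_+=(1+\rho_+)/2$ whenever Assumption~\ref{A:sand} is in force. Then \eqref{E:reg} holds w.o.p., by Hoeffding's inequality.

\subsection{The Key Lemma}

Out of equilibrium we do not know the law of the environment seen from the tagged particle. We work instead with the conditional law of its rank, given the unlabeled system. By \eqref{E:div}, this law solves an equation in divergence form. The equation is degenerate, because ranks cannot be exchanged across a large gap or inside a jam. We measure the degeneracy by
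\[
G(\xi)=\min\Big\{g\ge1:\ a_-\ell\le\sum_{x=1}^\ell\xi(x)\le a_+\ell\ \text{ for all }\ell\ge g\Big\}.
\]
We write $\nabla f(k)=f(k+1)-f(k)$.

\begin{lemma}\label{L:key}
Suppose Assumption~\ref{A:sand} holds. Let $\tau\le\infty$ be a stopping time, and let $f_t(k)=\prob(N_t=k,\ \tau>t\mid h_t)$. There is a measurable function $\caE$ such that, for all $t>0$,
\[
\E\sum_kf_t(k)^2\le\frac C{\sqrt t},\qquad
\E\sum_k\frac{(\nabla f_t(k))^2}{G(\xi_t^k)^{8}}\le\caE(t),\qquad
\int_t^\infty\caE(s)\,\dd s\le\frac C{\sqrt t}.
\]
The constant does not depend on $n$ or $\tau$.
\end{lemma}

These are the bounds that hold for the heat kernel on $\Z$. They will allow us to replace the coefficients of the equation by their equilibrium values, knowing only that local equilibrium holds on average.

\section{Time-Reversal and the Stationary Process}

\subsection{Forward and Backward Martingales}

The following is a form of the Lyons--Zheng decomposition.

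\begin{lemma}\label{L:fb}
Consider $\eta_t$ under $\nu_\rho$. Let $b=(y,y')$ range over a finite set of pairs with $p(y'-y)>0$. Let $V_b(s,\eta)$ be continuous in $s$, local in $\eta$, and independent of $\eta(y),\eta(y')$. Then
\[
\int_0^t\sum_b(\eta_s(y)-\eta_s(y'))V_b(s,\eta_s)\,\dd s
\]
is the sum of the terminal values of a martingale and of a martingale for the reversed process. Both have jumps at most $C\max_b\|V_b\|_\infty$ and bracket at most $C\int_0^t\sum_bV_b^2\,\dd s$. The same holds for $\zeta_t$ under $\nu_\rho^0$, if $y,y'\ne0$.
\end{lemma}

\begin{proof}
Add up $V_b/p(y'-y)$ over all jumps $b$ that occur in $[0,t]$. The compensator of this sum is $\int\sum_b\eta_s(y)(1-\eta_s(y'))V_b\,\dd s$. The reversed process sees the same jumps as going from $y'$ to $y$, and the jump $b$ does not change $V_b$. So by (F2) the backward compensator is $\int\sum_b\eta_s(y')(1-\eta_s(y))V_b\,\dd s$. Subtract the two compensated sums.
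\end{proof}

\subsection{An Application to the Height}

For $\rho\in I$, let $v=j'(\rho)$. We pass to the frame of the characteristic and subtract the affine solution:
\begin{equation}\label{E:hbar}
\bar h_s(y)=h_s(y+vs)-\rho(y+vs)+sj(\rho).
\end{equation}

\begin{lemma}\label{L:dev}
Under $\nu_\rho$, for $T,q\ge1$, $s\le T$ and $y\in\R$,
\[
\prob\Big(|\bar h_s(y)-\bar h_0(y)|>C\big(T^{3/8}q^{1/2}+T^{1/3}q^{2/3}\big)\Big)\le C\e^{-q}.
\]
\end{lemma}

\begin{proof}
We take $y=0$; the general case is the same. Every bound below fails with probability at most $C\e^{-q}$. For time integrals we get such bounds from $L^q$ bounds at a fixed time, by stationarity and the inequalities of Minkowski and Markov. Put
\[
\ell=T^{3/4}+T^{2/3}q^{1/3},\qquad b=\lceil\sqrt T\rceil,\qquad\bar\eta=\eta-\rho .
\]
Let $\psi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, and let $\psi_s(x)=\psi((x-vs)/\ell)$. For an integer $x_0<-\ell-mT-2r$, define
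\[
\Theta_s=h_s(x_0)-\rho x_0+sj(\rho)+\sum_{x>x_0}\psi_s(x)\bar\eta_s(x).
\]
By Hoeffding's inequality, $|\Theta_s-\bar h_s(0)|\le C\sqrt{q\ell}$, and likewise at time $0$.

A jump from $x$ to $x'$ changes $\Theta$ by $\psi_s(x')-\psi_s(x)$. So by (F4) the martingale part of $\Theta$ is at most $C(\sqrt{qT/\ell}+q/\ell)$. In the drift we expand $\eta(x)(1-\eta(x+z))$ in the variables $\bar\eta$. The constant terms cancel $j(\rho)$. The linear terms cancel the time derivative of $\psi_s$, since $v=m(1-2\rho)$, up to coefficients $O(\ell^{-2})$ on $O(\ell)$ sites. These contribute at most $CT\sqrt q\,\ell^{-3/2}$. What is left is a sum, over $z=1,\dots,r$, of terms
\[
\sum_x\alpha_s(x)\,\bar\eta_s(x)\bar\eta_s(x+z),
\]
where $|\alpha_s|\le C/\ell$ and $\alpha_s$ is supported on $O(\ell)$ sites.

As in \cite{GJ}, we replace $\bar\eta(x+z)$ by the average of $\bar\eta(x+z+i)$ over $0\le i<b$. This gives a quadratic form of mean zero, with $\|\mathsf A\|_{\rm HS}^2\le C/(\ell b)$ and $\|\mathsf A\|_{\rm op}\le C/\ell$. By (F3), its time integral is at most $CT(\sqrt{q/(\ell b)}+q/\ell)$. The error in the replacement is $\sum_x(\eta(x)-\eta(x+1))V_x$, where
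\[
V_x=\sum_{i=0}^{b-1}\Big(1-\frac{i+1}b\Big)\alpha_s(x-z-i)\,\bar\eta(x-z-i).
\]
This function depends only on sites to the left of $x$, and $|V_x|\le Cb/\ell$. The linear map $\bar\eta\mapsto(V_x)_x$ has squared Hilbert--Schmidt norm at most $Cb/\ell$ and operator norm at most $Cb/\ell$. Hence (F3) gives $\|\sum_xV_x^2\|_q\le C(b/\ell+qb^2/\ell^2)$. By Lemma~\ref{L:fb} and (F4), the time integral of the error is at most $C(\sqrt{qTb/\ell}+q\sqrt T\,b/\ell)$.

Altogether, $|\bar h_s(0)-\bar h_0(0)|\le C(\sqrt{q\ell}+T^{3/4}\sqrt{q/\ell}+Tq/\ell)$. Insert the value of $\ell$.
\end{proof}

\subsection{An Application to the Rank}

Let $\E_\xi$ refer to the process started from $\xi$, with the tag at the origin. Define
\[
s_T(\xi)=\frac1T\E_\xi N_T^2,\qquad H_T(\xi)=\frac2T\E_\xi H_{\pi_{0,T}}(0).
\]
By \eqref{E:div} and \eqref{E:Hpi},
\begin{align}
\frac1T\E_\xi N_T&=\frac12\big(H_T(\xi)-H_T(\theta^{-1}\xi)\big),\label{E:drift}\\
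H_T(\xi)&=\frac2T\sum_{d\ge0}\Big[\E_{\theta^{-d}\xi}(N_T-d-\tfrac12)^++\E_{\theta^{d+1}\xi}(-N_T-d-\tfrac12)^+\Big].\label{E:HT}
\end{align}
In particular $H_T$ and $s_T$ have the same mean under $\nu_\rho^0$. Fix $T$. By the Poisson bound, both functions are bounded and the series converges uniformly. By the finite speed of propagation, both are continuous at every $\xi$ with infinitely many particles on each side.

\begin{proposition}\label{P:eq}
For each $\rho\in(0,1)$ there is $\sigma^2(\rho)>0$ such that $s_T\to\sigma^2(\rho)$ and $H_T\to\sigma^2(\rho)$ in $L^4(\nu_\rho^0)$ as $T\to\infty$. The $L^4(\nu^0_\rho)$ norms of $s_T$ and $H_T$ are bounded uniformly in $T\ge1$ and $\rho$.
\end{proposition}

The function $\sigma^2$ is then bounded, and it is measurable as a limit of continuous functions.

\begin{proof}
We work under $\nu_\rho^0$. Index the jumps by pairs $b=(x,y)$ of sites, relative to the tagged particle. The jump $b$ has rate $c_b(\xi)=p(y-x)\xi(x)(1-\xi(y))$. It changes $N$ by $\delta_b(\xi)$, and it changes a function $u$ of the environment by $\nabla_bu(\xi)$. Let $\tilde P_b$ be its compensated counting process. For local $u$, stationarity gives
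\[
\caD(u):=\sum_b\E[c_b(\nabla_bu)^2]=-2\E[uLu],\qquad\text{where }L=\sum_bc_b\nabla_b .
\]

\emph{Step 1: moments.} The drift of $N$ is
\[
J(\xi)=\sum_z\operatorname{sgn}(z)p(z)\sum_y\big[\xi(y)(1-\xi(z))-\xi(-y)(1-\xi(z-y))\big],
\]
where $y$ lies strictly between $0$ and $z$. In each bracket, the second product arises from the first by a permutation of $[-r,r]\setminus\{0\}$. Write it as a product of transpositions of consecutive sites $y<y'$ of this set, so that $y'-y\in\{1,2\}$, and telescope. This gives
\[
J=\sum_{b=(y,y')}(\xi(y)-\xi(y'))V_b,
\]
with finitely many $V_b$ as in Lemma~\ref{L:fb}, none depending on $\rho$. That lemma and (F4) yield
\begin{equation}\label{E:mom}
\|N_t\|_q\le C_q\sqrt t\qquad(t\ge1),
\end{equation}
uniformly in $\rho$. Also $\E[(\xi(y)-\xi(y'))V_bu]=-\E[\xi(y)(1-\xi(y'))V_b\nabla_bu]$, and so $|\E[Ju]|\le C\caD(u)^{1/2}$. In the next three steps, constants may depend on $\rho$.

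\emph{Step 2: approximate correctors.} Let $\Pi_n$ be the conditional expectation given the sites in $[-n,n]$, with $n\ge r$. Since $\E[uLu]\le0$, we can solve $(n^{-1}-\Pi_nL)u_n=J$ in the finite dimensional range of $\Pi_n$. Then
\[
n^{-1}\|u_n\|_2^2+\tfrac12\caD(u_n)=\E[Ju_n]\le C\caD(u_n)^{1/2}.
\]
So $\caD(u_n)\le C$ and $\|u_n/n\|_2\to0$. Next, $Lu_n+J=u_n/n+(1-\Pi_n)Lu_n$. The only jumps that contribute to the last term are those of the tag and those with exactly one endpoint in $[-n,n]$. Their number is bounded, so this term is bounded in $L^2$. It is orthogonal to the range of $\Pi_n$, and therefore tends to zero weakly.

By weak compactness and Mazur's lemma, we may replace the $u_n$ by convex combinations, still local, such that for some functions $w_b$
\[
\|Lu_n+J\|_2\to0,\qquad\sum_b\E[c_b(\nabla_bu_n-w_b)^2]\to0 .
\]
Define a martingale with stationary increments, and its variance, by
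\[
M_t=\sum_b\int_0^t(\delta_b+w_b)(\zeta_{s-})\,\dd\tilde P_b(s),\qquad\sigma^2=\sum_b\E[c_b(\delta_b+w_b)^2].
\]
Dynkin's formula for $u_n$ shows that
\begin{equation}\label{E:R}
R_t:=N_t-M_t=\lim_n\,[u_n(\zeta_0)-u_n(\zeta_t)]\qquad\text{in }L^2 .
\end{equation}
By \eqref{E:mom}, $\|R_t\|_2\le C\sqrt t$ for $t\ge1$.

\emph{Step 3: moving the tag.} We claim that for local $u$ and $a\in\{0,1\}$,
\begin{equation}\label{E:path}
\|a+u\circ\theta-u\|_1\le C\Big(\sum_b\E[c_b(a\delta_b+\nabla_bu)^2]\Big)^{1/2}.
\end{equation}
Consider the event that the next particle is at $z$ and the first hole after it is at $y$. It has probability at most $\e^{-cy}$. On it, perform the following moves. Bring the tag to $z-1$ and the hole to $z+1$, by unit jumps. Let the tag jump to $z+1$, the other particle to $z-1$, and the tag to $z$. Finally, return the hole to $y$ and bring the other particle to $0$.

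These at most $Cy$ moves restore the unlabeled configuration and raise the rank of the tag by one. Each of them is an allowed jump or the inverse of one. Each intermediate environment is a fixed permutation of the coordinates of $\xi$, so its law on our event is dominated by $\nu_\rho^0$. By Cauchy--Schwarz, the event contributes at most $Cy\e^{-cy/2}$ times the square root in \eqref{E:path}. Summing over $z<y$ proves the claim.

Take $a=1$ and $u=u_n$. Since $u_n\circ\theta-u_n$ has mean zero, we get $1\le C\sigma$. Now take $a=0$ and $u=u_n-u_{n'}$. We find that $u_n\circ\theta-u_n$ converges in $L^1$, to a function of mean zero. Hence $\Gamma(\xi,k)=\lim_n[u_n(\theta^k\xi)-u_n(\xi)]$ exists in $L^1$ and is an ergodic sum. By Birkhoff's theorem,
\begin{equation}\label{E:sub}
\max_{|k|\le\ell}|\Gamma(\xi,k)|=o(\ell)\qquad\nu_\rho^0\text{-a.s.}
\end{equation}

\emph{Step 4: $\E|R_t|=o(\sqrt t)$.} Playing a sublinear corrector against a diffusive bound is an idea of Kozma and T\'oth \cite{KT}. Here it applies only to the difference between two particles. Let $N^k_t=\pi_{0,t}k-k$, and let $M^k$ and $R^k$ be the processes $M$ and $R$ for the particle of initial rank $k$. Their laws do not depend on $k$. By \eqref{E:R},
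\[
R_t^0-R_t^k=\Gamma(\zeta_t,\,k+N_t^k-N_t^0)-\Gamma(\zeta_0,k).
\]
Fix $K\ge1$ and let $\Lambda=\{1,\dots,\lceil K\sqrt t\rceil\}$. By \eqref{E:mom}, \eqref{E:sub} and the stationarity of $\zeta$, the right side is $o(\sqrt t)$ in probability, uniformly in $k\in\Lambda$. It is $O(\sqrt t)$ in $L^2$, and hence $o(\sqrt t)$ in $L^1$. We may therefore replace $R_t^0$ by the average of $R_t^k=N_t^k-M_t^k$ over $k\in\Lambda$.

The sum of the $N_t^k$ telescopes, by \eqref{E:div}. Thus
\[
\E\Big|\sum_{k\in\Lambda}N_t^k\Big|\le2\E H_{\pi_{0,t}}(0)=\E N_t^2\le Ct .
\]
For the martingales, fix $\eps>0$, and keep only the jumps $b$ with both endpoints in $[-\ell,\ell]$. For $\ell$ large this changes each $M_t^k$ by at most $\eps\sqrt t$ in $L^2$. A jump now affects at most $2\ell+1$ of the martingales, so their sum over $\Lambda$ has variance at most $C\ell|\Lambda|t$. Dividing by $|\Lambda|$, we obtain $\limsup_t\E|R_t|/\sqrt t\le C/K+\eps$. Here $K$ and $\eps$ are arbitrary.

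\emph{Step 5: conclusion.} Let $\mathsf Z$ be a standard Gaussian. By (F2) and the ergodic theorem, the hypotheses of the martingale central limit theorem hold under $\prob_\xi$ for almost every $\xi$. So $M_T/\sqrt T\Rightarrow\sigma\mathsf Z$ under $\prob_\xi$. With Step 4 and \eqref{E:mom}, this gives $\E_\xi\phi(N_T/\sqrt T)\to\E\phi(\sigma\mathsf Z)$ in $L^4(\nu_\rho^0)$, for every continuous $\phi$ of polynomial growth. This settles $s_T$.

In \eqref{E:HT}, put $d=\lfloor z\sqrt T\rfloor$. Each of the two expectations, divided by $\sqrt T$, converges in $L^4$ to $\E(\sigma\mathsf Z-z)^+$. Its norm is at most $C(1+z)^{-2}$, by \eqref{E:mom}. Hence $H_T\to4\int_0^\infty\E(\sigma\mathsf Z-z)^+\dd z=\sigma^2$ in $L^4$. The uniform bounds follow from \eqref{E:mom} in the same way.
\end{proof}

\section{Motion of Discrepancies and of the Height Function}

\subsection{An Approximate Maximum Principle}

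A \emph{discrepancy} between two coupled processes is a site where they differ. It has a sign. Coupling creates no discrepancies, but those of opposite sign can jump over each other, so the order of height functions is not preserved. Bramson and Mountford \cite{BM} observed that annihilations compensate for this. We need a quantitative and local version of their observation.

\begin{lemma}\label{L:max}
Let $h,h'$ be coupled height functions and $\Delta=h-h'+\mathrm{const}$. Let $|v|\le m$ and $w,T\ge1$, and suppose that $\Delta_0\le0$ on $[-w,w]$. Let $\tau$ be the first time $s$ at which $\Delta_s(vs-w)>0$ or $\Delta_s(vs+w)>0$. Then, for a constant $\beta>0$ and all $\lambda$,
\[
\prob\big(\Delta_s(x)>\lambda\text{ for some }s<\tau\wedge T,\ |x-vs|\le w\big)\le C(w+T)\e^{-\beta\lambda}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_s=\Z\cap[vs-w,vs+w]$ and $\Phi_s=\sum_{x\in\Lambda_s}|\e^{\beta\Delta_s(x)}-\e^{\beta\Delta_s(x-1)}|$. Consider a clock with endpoints $x<x'$ in $\Lambda_s$, pointing in either direction. If the discrepancies in $[x,x']$ have one sign, then $\Delta$ is monotone on $[x-1,x']$ before and after the ring, with the same values at the ends. So $\Phi$ does not change.

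In general, each discrepancy in $[x,x']$ contributes $\beta\e^{\beta\Delta(x)}(1+O(\beta))$ to $\Phi$, and their number does not increase. So the ring increases $\Phi$ by at most $C\beta^2\e^{\beta\Delta(x)}$. If there are opposite discrepancies at $y<y'$ in $[x,x']$, then the clock $(y,y')$ has positive rate by \eqref{E:p}. It annihilates them, which lowers $\Phi$ by at least $\beta\e^{\beta\Delta(x)}$ when $\beta$ is small. Each pair $(y,y')$ is charged in this way by boundedly many clocks. For small $\beta$, the clocks inside $\Lambda_s$ therefore give $\Phi$ a nonpositive drift.

Before time $\tau$ we have $\Delta\le C$ near the ends of $\Lambda_s$, because $\Delta$ is $1$-Lipschitz. So the remaining clocks and the motion of $\Lambda_s$ add at most $CT$ in expectation. Also $\Phi_0\le Cw$. On the event in the lemma, $\Phi$ exceeds $\e^{\beta(\lambda-1)}-C$. Optional stopping ends the proof.
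\end{proof}

\subsection{Localization Around a Characteristic}

The next lemma says that curvature of the initial data matters only within distance about $T^{3/4}$ of a characteristic. We use the notation \eqref{E:hbar}. The lattice may be shifted by any real number without affecting the proofs, so the origin can be placed at any real point.

\begin{lemma}\label{L:step}
Fix $K<\infty$ and $0<\eps<1/3$. Let $\rho\in I$ and $a\in\R$, and let $h_0$ be deterministic with
\[
\bar h_0(y)\le a+KT^{-9/8}y^2\qquad\text{for }|y|\le T^{17/16}.
\]
Then w.o.p.\ in $T$, uniformly in $\rho$, $a$ and $h_0$, we have $\bar h_s(0)\le a+T^{3/8+\eps}$ for all $s\le T$. The same holds with $-\bar h$ in place of $\bar h$.
\end{lemma}

\begin{proof}
Subtract $a$ from the height, and put $\kappa=T^{-9/8}$. Let $S(w)$ be the statement that w.o.p.
\[
\bar h_s(y)\le C\kappa w^2\qquad\text{for all }s\le T,\ |y|\le w,
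\]
for some constant $C$. The statement $S(T^{17/16})$ follows from the Poisson bound, since then $\kappa w^2=T$. We show that
\begin{equation}\label{E:iter}
S(w)\ \Longrightarrow\ S(wT^{-\eps/16})\qquad\text{if }\ T^{3/4+\eps/4}\le w\le T^{17/16}.
\end{equation}
After a bounded number of applications we have $\kappa w^2\le T^{3/8+\eps/2}$, and the lemma follows.

Let $C_1$ exceed both $K$ and the constant in $S(w)$. We couple $h$ to a barrier $h'$. Its initial law $\mu$ is a product measure, and its additive constant is deterministic. They are chosen so that $\E\bar h_0'(y)=C_1\kappa y^2$ at the sites with $|y|\le w+1$, and so that the density is $\rho$ elsewhere. All densities are within $C\kappa w\le CT^{-1/16}$ of $\rho$. Hence
\[
\|\dd\mu/\dd\nu_\rho\|_{L^2(\nu_\rho)}^2\le\exp(C\kappa^2w^3),\qquad\text{where }\kappa^2w^3\ge T^{3\eps/4}.
\]
Apply Lemma~\ref{L:dev} with $q$ a large multiple of $\kappa^2w^3$, and change the measure by Cauchy--Schwarz. We find that w.o.p.
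\[
|\bar h_s'(y)-\bar h_0'(y)|\le C\kappa w^2\big(T^{3/8}w^{-1/2}+(\kappa T)^{1/3}\big)\le C\kappa w^2T^{-\eps/8}.
\]
A union bound over integers and the Poisson bound make this simultaneous in $s\le T$ and $|y|\le w$. By Hoeffding's inequality, w.o.p.\ $|\bar h_0'(y)-C_1\kappa y^2|\le T^{\eps/8}\sqrt w\le\kappa w^2T^{-\eps/4}$ for $|y|\le w$. So, with $E=C\kappa w^2T^{-\eps/8}\ge T^{3/8}$, we have w.o.p.
\[
|\bar h_s'(y)-C_1\kappa y^2|\le E\qquad(s\le T,\ |y|\le w).
\]

By the hypothesis and by $S(w)$, the difference $\bar h-\bar h'-E$ is then nonpositive at $s=0$ and at $y=\pm w$. Lemma~\ref{L:max}, with $\lambda=E$, gives w.o.p.\ $\bar h_s(y)\le C_1\kappa y^2+3E$ in the whole region. Restricting to $|y|\le wT^{-\eps/16}$ proves \eqref{E:iter}. For the lower bound, use the barrier $-C_1\kappa y^2$ and exchange the roles of $h$ and $h'$ in Lemma~\ref{L:max}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:height}}

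We compare $h$ with classical solutions, as one does for monotone numerical schemes. By the Poisson bound and a union bound, it suffices to treat one point $(t,x)$. We may assume $\eps<1/3$. Let $\ell_\rho(s,z)=\rho z-sj(\rho)$ denote the affine solutions.

For the upper bound, put
\[
\phi(s,z)=\caH_th_0(x)+n^{1/3}+\max_{\rho\in I}\ell_\rho(s-t,z-x).
\]
At $s=0$, the maximum equals $(z-x+mt)^2/(4mt)$ as long as $(z-x+mt)/(2mt)\in I$. For such $z$ we have $\phi(0,z)\ge h_0(z)+n^{1/3}$. To the left and right of this range, $\phi(0,\cdot)$ is affine with slope $a_-$ and $a_+$ respectively. So \eqref{E:reg} gives $h_0\le\phi(0,\cdot)$ on $[-n^3,n^3]$.

Let $s<s'\le t$ and $d=t-s$. Fix $z$, let $\rho$ be the maximizer at $(s',z)$, and let $v=j'(\rho)$. Consider the point $(s,z_y)$, where $z_y=z-v(s'-s)+y$. There $\rho'\mapsto\ell_{\rho'}(s-t,z_y-x)$ is quadratic, with leading coefficient $-md$. Its derivative at $\rho$ is $y$ plus the corresponding derivative at $(s',z)$. The latter derivative, multiplied by $\rho'-\rho$, is nonpositive for $\rho'\in I$. Therefore
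\begin{equation}\label{E:tan}
\phi(s,z_y)\le\phi(s',z)+\ell_\rho(s-s',z_y-z)+\frac{y^2}{4md}.
\end{equation}
Take $s'-s=T=d^{8/9}$. Suppose that $h_s\le\phi(s,\cdot)+a$ on an interval. By \eqref{E:tan}, the Markov property and Lemma~\ref{L:step}, we have w.o.p.\ $h_{s'}\le\phi(s',\cdot)+a+CT^{3/8+\eps}$ on that interval, shortened by $n$ at each end.

Iterate from $s=0$ until $d\le n^{1/3}$, and cover the remaining time by the Poisson bound. There are at most $n$ steps, each longer than a fixed power of $n$. At most $CD^{1/9}$ of them have $d\in[D,2D]$, and each of these costs $CD^{1/3+8\eps/9}$. Summing over dyadic $D$ gives w.o.p.\ $h_t(x)\le\caH_th_0(x)+Cn^{4/9+8\eps/9}$.

For the lower bound, let $y_0$ be a maximizer for $\caH_th_0(x)$, and put
\[
\phi(s,z)=h_0(y_0)-n^{1/3}+\min_{\rho\in I}\ell_\rho(s+n^{1/3},z-y_0).
\]
By \eqref{E:reg} and $j\ge0$, we have $\phi(0,\cdot)\le h_0$ on $[-n^3,n^3]$. Extending the minimum to $\rho\in\R$ shows that $\phi(t,x)\ge\caH_th_0(x)-Cn^{1/3}$. The computation above now gives \eqref{E:tan} with the inequality reversed, with last term $-y^2/(4md)$, and with $d=s+n^{1/3}$. Iterate in the same way, shortening the last step so that it ends at $t$. \qed

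\subsection{Local Equilibrium Along the Trajectory}

From now on Assumptions \ref{A:sand} and \ref{A:W} are in force. By Theorem~\ref{T:height} and scaling, for each $K$ we have, in probability,
\begin{equation}\label{E:scaled}
\sup_{0<t\le K,\ |x|\le K}\Big|n^{-1/2}h_{nt}(nx)-\sqrt n\,\caH_t[u_0+W_n/\sqrt n](x)\Big|\to0 .
\end{equation}
By \eqref{E:gamma}, the function $F_t(y)=u_0(y)-(y-\gamma(t)+mt)^2/(4mt)$ is nonpositive and vanishes exactly on $\caM(t)$. Thus $\caH_tu_0(\gamma(t))=0$. For $y\in\caM(t)$ the slope of the parabola is $(y-\gamma(t)+mt)/(2mt)=\rho(t,y)$, so $\rho(t,y)\in[\rho_-,\rho_+]$.

\begin{lemma}\label{L:dan}
Consider a deterministic sequence for which $W_n\to W$ locally uniformly. Let $t_n\to t>0$, where either $t_n\equiv t$ or $t$ is regular. Then, uniformly for bounded $s$ and $z$,
\[
\sqrt n\,\caH_{t_n+s/\sqrt n}[u_0+W_n/\sqrt n]\big(\gamma(t_n)+z/\sqrt n\big)\to\max_{y\in\caM(t)}\big\{W(y)+\rho(t,y)z-j(\rho(t,y))s\big\}.
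\]
\end{lemma}

\begin{proof}
Let $\tilde\rho(y)=(y-\gamma(t)+mt)/(2mt)$. By Taylor's formula, the left side is the maximum, over $y$ in a fixed compact set, of
\[
\sqrt n\,F_{t_n}(y)+W(y)+\tilde\rho(y)z-j(\tilde\rho(y))s+o(1).
\]
Since $F_{t_n}\le0$ and $F_{t_n}\to F_t$, the maximizers accumulate in $\caM(t)$. This gives the upper bound. Testing with $y\in\caM(t_n)$ gives the lower bound.
\end{proof}

\begin{lemma}\label{L:loceq}
Let $t$ be regular and $K\ge1$. Let $F$ be bounded and $\nu^0_{\rho(t)}$-a.s.\ continuous. Then
\[
\int_0^1\dd s\ \E\,\frac1{2K\sqrt n}\sum_{|k|\le K\sqrt n}F\big(\xi^k_{nt+s\sqrt n}\big)\to\nu^0_{\rho(t)}(F).
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho(t)$. Let $\mu_n$ be the law of the configuration seen from a uniformly chosen point of the space-time box
\[
[nt,nt+\sqrt n]\times\{x\in\Z:|x-n\gamma(t)|\le K'\sqrt n\}.
\]
Every limit point of $\mu_n$ is stationary and translation invariant. By (F1), it has the form $\int\nu_\alpha\,\lambda(\dd\alpha)$. By \eqref{E:scaled} and Lemma~\ref{L:dan}, the height in the box is affine up to $o(\sqrt n)$ in probability, with slope $\rho$ in space and $-j(\rho)$ in time. By the Poisson bound we may take expectations of its increments. So the limit has mean density $\int\alpha\,\dd\lambda=\rho$ and mean current $\int j(\alpha)\,\dd\lambda=j(\rho)$. Since $j$ is strictly concave, $\mu_n\to\nu_\rho$.

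Let $\tilde F=\eta(0)(F-\nu_\rho^0(F))$, which has mean zero under $\nu_\rho$. The sum of $F(\xi^k)-\nu_\rho^0(F)$ over $|k|\le K\sqrt n$ is the sum of the translates of $\tilde F$ over a random interval of sites. For $K'$ large, this interval lies in the box with probability close to one, again by Lemma~\ref{L:dan}. Let $\tilde F_\ell$ be the average of $\ell$ consecutive translates of $\tilde F$. On that event, the absolute value of our sum is at most $C\ell$ plus the sum of the translates of $|\tilde F_\ell|$ over all sites of the box. Now $\mu_n(|\tilde F_\ell|)\to\nu_\rho(|\tilde F_\ell|)$, which tends to zero as $\ell\to\infty$. Let $n$, then $\ell$, then $K'$ tend to infinity.
\end{proof}

\section{Bounds on Gradients of Conditional Laws}

\subsection{Gaps and Jams}

\begin{lemma}\label{L:gaps}
Let $s\le2t$. Then w.o.p.\ in $t$, uniformly in $s$ and $n$, every interval $\Lambda\subset[-t^2,t^2]$ of at least $t^{1/4}$ ranks satisfies $\sum_{k\in\Lambda}G(\xi_s^k)^{16}\le C|\Lambda|$.
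\end{lemma}

\begin{proof}
By Assumption~\ref{A:sand}, we can couple so that $\eta_s^-\le\eta_s\le\eta_s^+$, where $\eta_s^\pm$ has law $\nu_{\rho_\pm}$. Let $G^-(x)$ be defined like $G$, for $\eta_s^-$ seen from $x$, using only the lower inequality. Define $G^+(x)$ from $\eta_s^+$, using only the upper one. Then $G(\xi_s^k)\le(G^-\vee G^+)(Y_s^k)$, and $G^\pm(x)$ has exponential tails.

Let $g=t^{1/200}$. W.o.p., $|h_s(0)|\le t^2$ and $G^\pm(x)\le g$ for all $|x|\le t^3$. Then the ranks in $\Lambda$ occupy an interval of at most $C|\Lambda|$ sites inside $[-t^3,t^3]$. Moreover the $G^\pm(x)$ then agree with their versions in which only $\ell\le g$ is tested. These versions are $g$-dependent, are bounded by $g+1$, and have bounded moments. Apply Hoeffding's inequality to the sums of their $16$th powers along residue classes modulo $\lceil g\rceil$. Then take a union bound over intervals of sites.
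\end{proof}

We say that a jump \emph{links} $k$ and $k+1$ if its cycle contains both ranks.

\begin{lemma}\label{L:link}
Start from $\xi$ with $G(\xi)\le g$. With probability at least $c$, some jump before time $Cg^2$ links the ranks $0$ and $1$.
\end{lemma}

\begin{proof}
Initially $Y^1-Y^0\le g$. Suppose that $Y^1-Y^0>r$. The clock $(Y^0,Y^0+z)$ changes $Y^0$ by at least $z$, for either sign of $z$, and no other clock decreases $Y^0$. The reverse holds for $Y^1$. So the gap is dominated by the difference of two independent walks with rates $p$, which is a symmetric walk. With probability at least $1/2$, we therefore have $Y^1-Y^0\le r$ at some first time before $T_1=Cg^2$.

Let $Q$ be the first hole to the right of $Y^1$. By the Poisson bound, the following holds up to time $T_1$ with probability at least $9/10$: we have $|Y^1|\le C_1T_1$, and at most $C_1T_1$ jumps cross each end of $(C_1T_1,C_2T_1]$. For $C_2$ large, that interval initially contains more than $2C_1T_1$ holes, since $G(\xi)\le g$. So with probability at least $2/5$ we reach, by time $T_1$, a state with $Y^1-Y^0\le r$ and $Q-Y^1\le CT_1$.

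Call a state with $Y^1-Y^0\le r$ \emph{ripe} if
\begin{itemize}
\item[(a)] $Q-Y^1\le r$, or
\item[(b)] $p(-z)>0$ for some $z>0$, and there is a hole in $[Y^1-2r,Y^1)$.
\end{itemize}
While $Y^1-Y^0\le r$ and the state is not ripe, no jump moves $Y^1$ or decreases $Y^0$. During this time the clock $(Q-z,Q)$ changes $Q$ by at most $-z$, and no other clock increases $Q$. So $Q$ is dominated by a walk with drift $-m$. With probability at least $1/2$, the state is ripe within a further time $CT_1$.

From a ripe state, boundedly many jumps produce a link. Suppose first that (a) fails. Let $x$ be the last hole before $Y^1$, so that $(x,Y^1+r]$ is full. The jumps $x+z\to x$, $x+2z\to x+z,\dots$ carry this hole to the right of rank $1$. So in both cases we may assume that $Y^0$ and $Q$ are at bounded distance from $Y^1$. Unit jumps to the right now bring both next to $Y^1$, and then the particle of rank $0$ jumps by two. With probability at least $c$, exactly these clocks ring nearby in the next unit of time.
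\end{proof}

\subsection{Proof of Lemma~\ref{L:key}}

The proof is an energy estimate followed by Nash's argument \cite{N}. As for degenerate dynamic conductances \cite{BR}, we control the gradient on a bond by waiting until the bond is used. Let $\caN(t)=\E\sum_kf_t(k)^2$.

\emph{Step 1: dissipation.} Let $t<t'$, $\pi=\pi_{t,t'}$ and $e(i)=f_{t'}(\pi i)-f_t(i)$. The family $(f_{t'}(\pi i))_i$ is a function of $h_t$ and of the clocks after time $t$, and these clocks are independent of $\caF_t$. Hence
\[
\E\sum_if_{t'}(\pi i)f_t(i)=\E[f_{t'}(N_{t'})\one_{\tau>t}]\ge\E[f_{t'}(N_{t'})\one_{\tau>t'}]=\caN(t').
\]
Expanding the square gives
\begin{equation}\label{E:diss}
\E\sum_ie(i)^2\le\caN(t)-\caN(t').
\end{equation}
In particular $\caN$ is nonincreasing.

\emph{Step 2: two histories.} Name the particles by their ranks at time $t$. Suppose that, at a time $s\in[t,t'-1]$, particle $i$ is at $x$ and can jump to an empty site $z$, passing over particle $i'$ at $y$. We compare two histories of the interval between $x$ and $z$ during $[s,s+1]$. In both, no other clock with an endpoint in this interval rings.
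\begin{itemize}
\item If $z>x$, the first history is the jump $x\to z$. The second is $y\to z$ followed by $x\to y$.
\item If $z<x$, the first history is $x\to z$, $y\to x$, $z\to y$. The second has no jump.
\end{itemize}
By \eqref{E:p}, each history has probability at least $c$. They lead to the same height function, and $i$ ends in the first where $i'$ ends in the second. So, given $\caF_s$, the laws of $(h_{t'},\pi i)$ and of $(h_{t'},\pi i')$ both dominate $c$ times one probability measure. It follows that
\[
(f_t(i)-f_t(i'))^2\le C\,\E[e(i)^2+e(i')^2\mid\caF_s].
\]

Take $t'=t+T+1$. An \emph{overtaking} is a jump together with a pair $(i,i')$ such that $i$ passes over $i'$ in that jump. Let $\mathcal Q$ be the sum of $(f_t(i)-f_t(i'))^2$ over all overtakings in $[t,t+T]$. At any moment a particle belongs to boundedly many possible overtakings, and each has a bounded rate. Passing to the compensator and using \eqref{E:diss}, we get
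\begin{equation}\label{E:Q}
\E\mathcal Q\le CT\big(\caN(t)-\caN(t+T+1)\big).
\end{equation}

\emph{Step 3: chaining.} Let $T=Cg^2$, as in Lemma~\ref{L:link}. Let $\mathcal S_k$ be the set of overtakings in $[t,t+T]$ whose jump has $k$ or $k+1$ in its cycle. Suppose that $G(\xi_t^k)\le g$. By Lemma~\ref{L:link} and the Poisson bound, the following has conditional probability at least $c$ given $\caF_t$: some jump links $k$ and $k+1$, and $|\mathcal S_k|\le CT$.

All particles in the cycle of one jump are connected through the jumper. So successive occupants of rank $k$ are connected by the pairs in $\mathcal S_k$, and so are those of rank $k+1$. The linking jump connects the two families. On this event, Cauchy--Schwarz gives
\[
(\nabla f_t(k))^2\le CT\sum_{\mathcal S_k}(f_t(i)-f_t(i'))^2 .
\]
The left side is $\caF_t$-measurable, and each overtaking lies in at most $r+1$ of the sets $\mathcal S_k$. So \eqref{E:Q} yields
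\[
\E\sum_k\one\{G(\xi_t^k)\le g\}(\nabla f_t(k))^2\le Cg^4\big(\caN(t)-\caN(t+Cg^2+1)\big).
\]
Multiply by $g^{-8}$ and sum over $g\ge1$. This proves the second bound of the lemma, with
\begin{equation}\label{E:EE}
\caE(t)=C\sum_{g\ge1}g^{-4}\big(\caN(t)-\caN(t+Cg^2+1)\big),\qquad\text{and then}\quad\int_t^\infty\caE\le C\caN(t).
\end{equation}

\emph{Step 4: decay.} It remains to prove $\caN(t)\le C/\sqrt t$. For this we may take $\tau=\infty$, which only increases $f_t$. Let $t$ be large, $s\in[t,2t]$ and $t^{1/4}\le\ell\le\sqrt t$. On the event of Lemma~\ref{L:gaps}, every block $\Lambda\subset[-t^2,t^2]$ of $\ell$ ranks satisfies
\[
\sum_\Lambda f_s^2\le\frac2\ell\Big(\sum_\Lambda f_s\Big)^2+2\ell\Big(\sum_\Lambda|\nabla f_s|\Big)^2
\le\frac2\ell\sum_\Lambda f_s+C\ell^2\sum_{k\in\Lambda}\frac{(\nabla f_s(k))^2}{G(\xi_s^k)^8}.
\]
Sum over disjoint blocks that cover $[-t^2/2,t^2/2]$. By the Poisson bound, $N_s$ lies in this range w.o.p. We obtain $\caN(s)\le2/\ell+C\ell^2\caE(s)+C/t$. Averaging over $s$ and using \eqref{E:EE},
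\[
\caN(2t)\le\frac2\ell+\frac{C\ell^2}t\,\caN(t)+\frac Ct .
\]
Choose $\ell=\lfloor\eps\sqrt t\rfloor$ with $C\eps^2\le1/2$. Then $\sqrt{2t}\,\caN(2t)\le C+2^{-1/2}\sqrt t\,\caN(t)$ for all large $t$. Since $\caN\le1$, the function $\sqrt t\,\caN(t)$ is bounded. \qed

\section{Finite Dimensional Convergence and Tightness}

We now combine Lemma~\ref{L:key} with the equilibrium result, Proposition~\ref{P:eq}. Let $a(t)=\sigma^2(\rho(t))$. This function is bounded and is defined for almost every $t$.

\begin{proposition}\label{P:mp}
Let $\varphi\in C_c^\infty(\R)$ and $K<\infty$. Uniformly over stopping times $\tau\le K$ of the filtration $(\caF_{nt})_t$,
\[
\E\Big[\varphi(B_n(\tau))-\varphi(0)-\frac12\int_0^\tau a(t)\varphi''(B_n(t))\,\dd t\Big]\to0 .
\]
\end{proposition}

\begin{proof}
Enlarge $K$ so that $\varphi$ is supported in $(-K+1,K-1)$. Let $f_t$ be as in Lemma~\ref{L:key}, for the stopping time $n\tau$. Put $\varphi_n(k)=\varphi(k/\sqrt n)$ and $a_t=a(t/n)$, and fix $T\ge1$. By the Poisson bound,
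\[
\E\int_0^{n\tau}\frac{\varphi_n(N_{t+T})-\varphi_n(N_t)}T\,\dd t=\E\varphi_n(N_{n\tau})-\varphi(0)+o(1).
\]
Condition the integrand on $\caF_t$. By Taylor's formula and \eqref{E:drift}, on $\{N_t=k\}$ it becomes
\[
\tfrac12\varphi_n'(k)\big(H_T(\xi_t^k)-H_T(\xi_t^{k-1})\big)+\tfrac12\varphi_n''(k)s_T(\xi_t^k)+O_T(n^{-3/2}).
\]
Now condition on $h_t$ and sum by parts, after subtracting the constant $a_t$ from $H_T$. Up to $o(1)$, the expectation in the proposition equals
\begin{equation}\label{E:err}
\frac12\int_0^{Kn}\E\sum_k\Big[-\nabla(f_t\varphi_n')(k)\big(H_T(\xi_t^k)-a_t\big)+f_t(k)\varphi_n''(k)\big(s_T(\xi_t^k)-a_t\big)\Big]\dd t .
\end{equation}
Define
\[
\delta_n(t)=n^{-1/2}\,\E\sum_{|k|\le K\sqrt n}\big(|H_T(\xi_t^k)-a_t|+|s_T(\xi_t^k)-a_t|\big)^4 .
\]
This quantity does not depend on $\tau$, and it is bounded by a constant $C_T$.

By Lemma~\ref{L:gaps}, for each $t\le Kn$ we have $\sum_{|k|\le K\sqrt n}G(\xi_t^k)^{16}\le C\sqrt n$ w.o.p.\ in $n$. The complementary event contributes $o(1)$ to \eqref{E:err}. On the good event we use Cauchy--Schwarz twice. The integrand is then bounded by
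\[
C\big(n^{-1/2}\caE(t)^{1/2}+n^{-1}\caN(t)^{1/2}\big)\,n^{1/4}\delta_n(t)^{1/4}.
\]
Let $\bar\delta_{n,i}$ be the average of $\delta_n$ over $[2^{-i}Kn,2^{1-i}Kn]$. By Lemma~\ref{L:key}, this time interval contributes at most $C2^{-i/4}\bar\delta_{n,i}^{1/4}$. So \eqref{E:err} is bounded in absolute value by
\[
C\sum_{i\ge1}2^{-i/4}\,\bar\delta_{n,i}^{\,1/4}+o(1),
\]
where $C$ does not depend on $T$ or $\tau$.

Fix $i$. Up to $o(1)$, we may replace $\delta_n(nt)$ in $\bar\delta_{n,i}$ by $\int_0^1\delta_n(nt+s\sqrt n)\,\dd s$. We may also replace $a(t+s/\sqrt n)$ by $a(t)$ there, since translations are continuous in $L^1$. Lemma~\ref{L:loceq} and bounded convergence then show that $\bar\delta_{n,i}$ tends to the average, over $t\in[2^{-i}K,2^{1-i}K]$, of
\[
2K\,\nu^0_{\rho(t)}\Big(\big(|H_T-a(t)|+|s_T-a(t)|\big)^4\Big).
\]
By Proposition~\ref{P:eq}, this is bounded uniformly in $T$ and $t$, and it tends to zero as $T\to\infty$ for each regular $t$. Let $n\to\infty$ and then $T\to\infty$, using dominated convergence both times.
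\end{proof}

\begin{proof}[Proof of Theorems \ref{T:rank} and \ref{T:main}]
Let $\tau\le\tau'\le K$ be stopping times, and let $E$ be an event determined at time $\tau$. Apply Proposition~\ref{P:mp} to $\tau$, and to the stopping time that equals $\tau'$ on $E$ and $\tau$ off $E$. Subtract, and integrate over level sets. We find
\begin{equation}\label{E:weights}
\E\Big[\Psi\Big(\varphi(B_n(\tau'))-\varphi(B_n(\tau))-\frac12\int_\tau^{\tau'}a(t)\varphi''(B_n(t))\,\dd t\Big)\Big]\to0,
\end{equation}
uniformly in $\tau,\tau'$ and in variables $|\Psi|\le1$ determined at time $\tau$.

\emph{Tightness.} Suppose $\tau'-\tau\le\delta$. Use \eqref{E:weights} once for $\varphi^2$ with $\Psi=1$, and once for $\varphi$ with $\Psi$ a multiple of $\varphi(B_n(\tau))$. This gives
\[
\E\big(\varphi(B_n(\tau'))-\varphi(B_n(\tau))\big)^2\le C\delta+o(1).
\]
By Aldous' criterion, $\varphi(B_n)$ is tight. Next, take $\varphi(\cdot/R)$ with $0\le\varphi\le1$, $\varphi(0)=1$ and support in $[-1,1]$, and stop when $|B_n|$ first exceeds $R$. This shows that $\prob(\sup_{t\le K}|B_n(t)|>R)\le CK/R^2+o(1)$. Hence $B_n$ is tight. Its jumps are at most $r/\sqrt n$, so all limits are continuous.

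\emph{The limit of the rank.} Let $(W,B^*)$ be a limit point of $(W_n,B_n)$. In \eqref{E:weights}, take deterministic times, and let $\Psi$ be a continuous function of $W_n$ and of the past of $B_n$. We see that $B^*$ solves the martingale problem for $\frac12a(t)\partial_x^2$, in the filtration generated by $B^*$ and all of $W$. So $B^*$ is a continuous local martingale with the deterministic bracket $A$. It therefore has the law of $B\circ A$ and is independent of $W$.

\emph{The position.} Let $Z_n(t)$ be the left side of \eqref{E:main}. By Skorohod's representation, we may assume that $(W_n,B_n)\to(W,B^*)$ and that \eqref{E:scaled} holds, almost surely. Let $t_n\to t>0$, where $t_n\equiv t$ or $t$ is regular. By Lemma~\ref{L:dan}, the nondecreasing functions
\[
z\mapsto n^{-1/2}h_{nt_n}\big(n\gamma(t_n)+\sqrt n\,z\big)
\]
converge to $z\mapsto\max_{y\in\caM(t)}\{W(y)+\rho(t,y)z\}$. This limit is an increasing bijection of $\R$. Since $h_t(X_t)=N_t$, the $n$th function takes the value $B_n(t_n)$ at $z=Z_n(t_n)$. Therefore $Z_n(t_n)$ converges to the solution $z$ of
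\[
\max_{y\in\caM(t)}\{W(y)+\rho(t,y)z\}=B^*(t),
\]
and this solution is $Z(t)$.

Finally let $t_n\to0$. The function $\caH_tu_0$ vanishes at $\gamma(t)$ and has slopes at least $\rho_-$. Moreover, $\sqrt n\,\caH_t[u_0+W_n/\sqrt n](x)$ differs from $\sqrt n\,\caH_tu_0(x)$ by at most $\sup_{|y-x|\le mt}|W_n(y)|$. Since $W(0)=B^*(0)=0$, the same monotonicity argument gives $Z_n(t_n)\to0$.

Thus $Z_n\to Z$ at every time, and uniformly on compact intervals without shock times. This proves Theorem~\ref{T:rank}, and Theorem~\ref{T:main} is a special case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} M. Biskup and P.-F. Rodriguez. Limit theory for random walks in degenerate time-dependent random environments. \emph{J. Funct. Anal.} 274, 2018.

\bibitem{BM} M. Bramson and T. Mountford. Stationary blocking measures for one-dimensional nonzero mean exclusion processes. \emph{Ann. Probab.} 30, 2002.

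\bibitem{CD} N. Crawford and W. De Roeck. Invariance principle for `push' tagged particles for a Toom interface. arXiv preprint, 2016.

\bibitem{FF} P. A. Ferrari and L. R. G. Fontes. Shock fluctuations in the asymmetric simple exclusion process. \emph{Probab. Theory Related Fields} 99, 1994.

\bibitem{GJ} P. Gon\c calves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.

\bibitem{JL} M. Jara and C. Landim. Nonequilibrium central limit theorem for a tagged particle in symmetric simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42, 2006.

\bibitem{JLS} M. Jara, C. Landim and S. Sethuraman. Nonequilibrium fluctuations for a tagged particle in mean-zero one-dimensional zero-range processes. \emph{Probab. Theory Related Fields} 145, 2009.

\bibitem{K} C. Kipnis. Central limit theorems for infinite series of queues and applications to simple exclusion. \emph{Ann. Probab.} 14, 1986.

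\bibitem{KV} C. Kipnis and S. R. S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104, 1986.

\bibitem{KLO} T. Komorowski, C. Landim and S. Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.

\bibitem{KT} G. Kozma and B. T\'oth. Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices. \emph{Ann. Probab.} 45, 2017.

\bibitem{L} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{N} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.

\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.

\bibitem{R91} F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140, 1991.

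\bibitem{R94} F. Rezakhanlou. Evolution of tagged particles in non-reversible particle systems. \emph{Comm. Math. Phys.} 165, 1994.

\bibitem{R02} F. Rezakhanlou. A central limit theorem for the asymmetric simple exclusion process. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38, 2002.

\bibitem{RV} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. \emph{Electron. Commun. Probab.} 18, 2013.

\bibitem{Sa} E. Saada. A limit theorem for the position of a tagged particle in a simple exclusion process. \emph{Ann. Probab.} 15, 1987.

\bibitem{Sep} T. Sepp\"al\"ainen. Diffusive fluctuations for one-dimensional totally asymmetric interacting random dynamics. \emph{Comm. Math. Phys.} 229, 2002.

\bibitem{Se} S. Sethuraman. Diffusive variance for a tagged particle in $d\le2$ asymmetric simple exclusion. \emph{ALEA} 1, 2006. arXiv:math/0701660.

\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau. Diffusive limit of a tagged particle in asymmetric simple exclusion processes. \emph{Comm. Pure Appl. Math.} 53, 2000.

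\bibitem{V} S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 31, 1995.

\end{thebibliography}

\end{document}
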